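\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{A polynomial bound for exponential sums over orbits in $\F_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an exponential sum over $p^\delta$ distinct consecutive powers of an element of $\F_p^\times$ saves a factor $p^{\delta^C}$, where $C$ is an absolute constant. In particular, the Bourgain--Glibichuk--Konyagin theorem holds with polynomial, instead of exponential, dependence on $\delta$. The proof combines entropy arguments with a construction of integer polynomials related to Erd\H{o}s--Szekeres products.
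\end{abstract}

\maketitle

\section{Introduction}
Write $e_p(y)=e^{2\pi iy/p}$. A theorem of Bourgain, Glibichuk, and Konyagin~\cite{BGK} says that a subgroup $H\leq\F_p^\times$ with at least $p^\delta$ elements satisfies
\begin{equation}\label{bgk}
\max_{\xi\neq0}\Big|\sum_{x\in H}e_p(\xi x)\Big|\ll p^{-\ve}|H|
\end{equation}
for some $\ve>0$ depending only on $\delta$. Peluse~\cite{P} extended this to orbits of subgroups of $\mathrm{GL}_d(\F_p)$. Already for $d=1$, the known exponents decay exponentially in $1/\delta$. Bourgain~\cite{B} obtained $\ve=\exp(-O(1/\delta))$. The sharpest estimate we know of in the literature is Shkredov's $\ve=\delta2^{-7-2/\delta}$ (see~\cite[Corollary 16]{Sh} and the discussion in~\cite{Kw}). These bounds give cancellation only for $|H|\geq p^{C/\log\log p}$. We prove that a fixed power of $\delta$ is admissible, and that it suffices to sum over a segment of an orbit:

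\begin{theorem}\label{MT}
There is an absolute constant $C$ with the following property. If $p$ is prime, $0<\delta\leq1/2$, $N\geq p^\delta$, and $g\in\F_p^\times$ has order at least $N$, then
\[
\max_{\xi\neq0}\Big|\sum_{j=0}^{N-1}e_p(\xi g^j)\Big|\leq2p^{-\delta^C}N.
\]
\end{theorem}

Taking $N$ to be the order of $g$ gives (\ref{bgk}) with $\ve=\delta^C$. This is optimal up to the value of $C$, since Parseval's identity forces $\ve\leq\delta/2$. The theorem is uniform in $\delta$, so it gives cancellation as soon as $N\geq\exp((\log p)^{1-c})$ with $c<1/C$. We make no attempt to compute $C$, and we do not treat $d>1$.

The arguments of~\cite{B},~\cite{BGK}, and~\cite{Sh} iterate a sum-product estimate. Each step multiplies the number of summands by a constant and gains a fixed power of $|H|$, so about $1/\delta$ steps are needed. This would still be so with Lewko's recent Szemer\'edi--Trotter theorem for $\F_p$~\cite{L} as the input. The difficulty is that sums of powers of $g$ might behave like a ball in a lattice of large rank, on which $g$ acts as an isometry. For an actual lattice, the lower bounds for heights of algebraic numbers rule this out. Konyagin~\cite{Ko} used such bounds to control sums that are extremely close to $|H|$. In our range no actual lattice is available, and we work instead with a random variable $W$ whose entropy barely increases when certain dilates $xZ$ of another random variable are added to it. The key step shows that the set of such $x$ is closed under division by $1-u$ for many powers $u$ of $g$. It is modelled on the fact that differences of algebraic numbers of small height are nearly units (compare~\cite{LM}).

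Sum-product theory enters through two results of Bourgain, each of which we use once:

\begin{theorem}[Bourgain~\cite{B}]\label{Bour}
There are absolute constants $c,\tau>0$ and $r_0\in\mathbb{N}$ such that the following hold for all large $p$.
\begin{enumerate}
\item If $A\subset\F_p$, $B\subset\F_p^\times$, and $|B|\leq|A|$, then the number of solutions of $a_1-ba_2=a_3-ba_4$ with $a_i\in A$ and $b\in B$ is $\ll\min(|B|,p/|A|)^{-c}|A|^3|B|$.
\item If $X_1,\dots,X_{r_0}$ are independent and uniform on subsets of $\F_p$ of size at least $p^{1/13}$, then $|\E\,e_p(X_1\cdots X_{r_0})|\leq p^{-\tau}$.
\end{enumerate}
\end{theorem}

Section~\ref{prelims} fixes conventions and collects facts about entropy. In Section~\ref{absorb}, we construct $W$ and $Z$ under the assumption that many tuples of powers of $g$ have few distinct sums. Section~\ref{polys} constructs the polynomials needed for division. We use them in Section~\ref{props} to show that $W$ also absorbs a long sequence of dilates by powers of $2$. Section~\ref{groups} turns these dilates into approximate groups and shows that such groups must grow. The resulting contradiction proves Theorem~\ref{MT} in Section~\ref{proof}.

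\section{Preliminaries}\label{prelims}
Since we argue by contradiction, we work with a sequence of quadruples $(p,g,N,\delta)$ satisfying the hypotheses of Theorem~\ref{MT}. All objects may depend on the index of the sequence, and implied constants may not. Assertions are made for large indices, and we pass to subsequences freely.

\begin{definition}
A quantity $\ve\geq0$ is \textbf{negligible}, written $\ve\approx0$, if for every fixed $A$ we eventually have $\ve\leq\delta^A$. A power of two $m$ is \textbf{admissible} for $\ve$ if $1/m$, $m^A\ve$, and $m^A/\log p$ are negligible for every fixed $A$.
\end{definition}

We assume throughout that $1/\log p\approx0$. Any finite list of negligible quantities then has an admissible $m$: if they and $1/\log p$ are at most $\delta^\omega$ with $\omega\to\infty$, take $m$ close to $\delta^{-\sqrt\omega}$. When a quantity is said to be negligible for all $x$ in a set, we mean that its maximum over the set is negligible.

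Put $\Gamma=\{g^j:0\leq j<N\}$. The \emph{codensity} of $E\subset\Gamma^k$ is $\log_p(N^k/|E|)$, and $E$ is \emph{dense} if this is negligible. Call the intersection of $\Gamma^k$ with a diagonal line in the exponents a \emph{line}. The set $\Gamma^k$ is partitioned into at most $kN^{k-1}$ lines, each contained in $\{x\mathbf s:x\in\Gamma\}$ for some $\mathbf s$. Hence, if $\log_pk\approx0$,
\begin{equation}\label{line}
E\subset\Gamma^k\text{ dense}\ \Longrightarrow\ \{x\in\Gamma:x\mathbf s\in E\}\text{ is dense for some }\mathbf s\in\Gamma^k.
\end{equation}

Entropy $\HH$ and mutual information $\II$ are taken to base $p$, so a random variable in $\F_p$ has entropy at most $1$. We write $U_A$ for a uniform random element of $A$. For independent random variables in $\F_p$, set
\begin{align*}
\Delta(W,Z)&=\HH(W+Z)-\HH(W)=\II(Z;W+Z),\\
d(X,Y)&=\HH(X-Y)-\tfrac12\HH(X)-\tfrac12\HH(Y).
\end{align*}
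Both depend only on the two distributions, and both are unchanged by a common nonzero dilation. Submodularity of entropy gives, for independent variables,
\begin{equation}\label{tri}
\begin{aligned}
\Delta(W,Y+Z)&\leq\Delta(W,Y)+\Delta(W,Z),\\
\Delta(W,Z)&\leq\Delta(W,V)+\Delta(V,Z),
\end{aligned}
\end{equation}
and, when the $Z_i$ are independent copies of $Z$,
\begin{equation}\label{self}
\Delta(Z_1+\dots+Z_k,Z)\leq1/k.
\end{equation}
The Ruzsa distance $d$ satisfies the triangle inequality, as well as $|\HH(X)-\HH(Y)|\leq2d(X,Y)$ and $d(X,-Y)\leq3d(X,Y)$.

A \emph{family} is a random probability distribution on $\F_p$. An example is $X|T$, the distribution of $X$ given the value of $T$. We extend sums, $\HH$, $\Delta$, and $d$ to families by drawing the distributions independently and averaging. The inequalities above remain true. Conditioning can only decrease $\Delta$ in its second argument, that is, $\Delta(W,X|T)\leq\Delta(W,X)$. For independent $V,W,Z$ we have
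\begin{equation}\label{two}
\II(Z+V;Z+W)=\Delta(W,Z)-\Delta(W,Z|Z+V).
\end{equation}
Parts (1)--(3) of the next lemma are in Sections 4 and 5 and Appendix A of~\cite{GGMT}. Part (4) is in~\cite{GMT}.

\begin{lemma}\label{ent}
The following hold for random variables in $\F_p$.
\begin{enumerate}
\item If $X,X',Y,Y'$ are independent, then
\[
d(X+X',Y+Y')+d(X|X+X',\,Y|Y+Y')\leq d(X,Y)+d(X',Y').
\]
\item If $Y'$ is an independent copy of $Y$, then $d(Y,Y+Y')$ and $d(Y,Y|Y+Y')$ are $O(d(Y,Y))$.
\item For any pair $(X,Y)$, with $z$ distributed as $X+Y$,
\[
\E_z\,d(X|X+Y=z,\,Y|X+Y=z)\leq3\II(X;Y)+2\HH(X+Y)-\HH(X)-\HH(Y).
\]
\item For any $Y$ there is a set $A$ with $d(U_A,Y)\ll d(Y,Y)+1/\log p$.
\end{enumerate}
\end{lemma}

We also need the combinatorial counterpart of (3). It follows from~\cite[Theorem 2.29]{TV} and Ruzsa's inequalities.

\begin{theorem}[Balog--Szemer\'edi--Gowers]\label{BSG}
Let $\mathcal G\subset A_1\times A_2$ have size at least $|A_1||A_2|/K$. Suppose that $a_1+a_2$ takes at most $K'|A_1|^{1/2}|A_2|^{1/2}$ values on $\mathcal G$, where $K,K'\geq1$. Then some $A\subset A_1$ satisfies $|A|\gg|A_1|/K$ and $|A\pm A|\ll(KK')^{O(1)}|A|$.
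\end{theorem}

Call a family \emph{equivariant} if it is obtained by choosing $\mathbf s$ uniformly from a dense subset of $\Gamma^k$, where $\log_pk\approx0$, and then drawing from a family $\bY_{\mathbf s}$. Here we require that $\bY_{\mathbf s}$ be defined for all $\mathbf s\in(\F_p^\times)^k$ and that $\bY_{x\mathbf s}=x\bY_{\mathbf s}$. The next lemma is the pigeonhole step in the almost-periodicity argument of Croot and Sisask~\cite{CS}.

\begin{lemma}\label{cs}
Suppose that an equivariant family lies in a set $\mathcal D$ of distributions with probability $\gg\delta$. Then there are a random variable $Y$ and a dense $S\subset\Gamma$ such that $xY\in\mathcal D$ for all $x\in S$.
\end{lemma}
\begin{proof}
The tuples $\mathbf s$ for which $\bY_{\mathbf s}\in\mathcal D$ with probability $\gg\delta$ form a dense set. By (\ref{line}), there is an $\mathbf s$ such that $x\bY_{\mathbf s}\in\mathcal D$ with probability $\gg\delta$ for a dense set of $x$. Averaging gives a suitable member $Y$ of $\bY_{\mathbf s}$.
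\end{proof}

\section{An absorbing random variable}\label{absorb}
For $x\in\F_p^n$ and $B\subset\{1,\dots,n\}$, let $x_B$ be the restriction of $x$ to $B$. Let $\Sigma_B(x)$ be the sum of the coordinates in $B$, and let $\Sigma(x)$ be the sum of all coordinates. In this section $m=2^T$ is fixed, and a set is \emph{thick} if $m$ is admissible for its codensity. The following proposition plays the role of a Balog--Szemer\'edi--Gowers theorem for many summands (compare~\cite{BC}), with only polynomial losses.

\begin{proposition}\label{A}
Suppose that some thick $E\subset\Gamma^{m^6}$ has $|\Sigma(E)|\leq p^{1/12}$. Then there are a random variable $W$, a symmetric random variable $Z$, and a dense $S\subset\Gamma$ such that
\[
\HH(W)\leq\tfrac12,\qquad\HH(Z)\gg\delta,\qquad\Delta(W,xZ)\approx0\quad(x\in S).
\]
\end{proposition}

The coordinates of a random element of $E$ are not independent, whereas the conclusion concerns independent variables. The next inequality bridges this gap. For a pair of random variables, put
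\[
\iota(G,G')=\II(G;G')+\II(G;G'-G).
\]

\begin{lemma}\label{key}
If $W$, $Z$, and the pair $(G,G')$ are independent, then
\[
\Delta(W+G',Z)\leq\II(Z+G;Z+W)+\iota(G,G').
\]
\end{lemma}
\begin{proof}
Put $X=Z+W+G'$ and $O=Z+G$. The left side is $\II(Z;X)$, which is at most $\II(O;X)+\II(Z;X|O)$. The first term satisfies
\[
\II(O;X)\leq\II(O;Z+W)+\II(O;G'|Z+W)\leq\II(O;Z+W)+\II(G;G').
\]
Since $X-O=W+G'-G$, the second is at most $\II(Z,G;W+G'-G)\leq\II(G;G'-G)$.
\end{proof}

Next we find the variables to which Lemma~\ref{key} will be applied.

\begin{lemma}\label{scale}
There is an absolute constant $C_0\geq1$ such that the following holds. Let $k\leq m^3$ and $T^{-1/2}\leq\eta\leq1$, and let $E\subset\Gamma^{m^3k}$ be thick with $|\Sigma(E)|\leq p^\alpha$. Then one of the following is true.
\begin{enumerate}
\item Some thick $E'\subset\Gamma^k$ has $\log_p|\Sigma(E')|\leq(1+\eta)^{-T}\alpha$.
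\item There are random variables $G_0,G_1,G_2$, a set $A$ with $|A|\geq p^{\delta/2}$, and a thick $S\subset\Gamma$ such that $\HH(G_2)\leq\alpha$,
\[
\iota(G_0,G_1)+\iota(G_1,G_2)\ll1/m,
\]
and $\Delta(\pm sG_0,U_A)\leq C_0\eta\HH(U_A)$ for all $s\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=m^3k$ and let $X$ be uniform on $E$. If $B$ runs over disjoint blocks of coordinates, then $\sum_B\HH(X_B)$ exceeds the joint entropy of the $X_B$ by at most the codensity of $E$. So $\sum_B\II(X_B;F)\leq2$ for every function $F$ of $X$ with values in $\F_p$. We can therefore choose blocks $B_0\subset B_1$, of sizes $mk$ and $m^2k$, with
\begin{equation}\label{blocks}
\II(X_{B_1};\Sigma(X))\ll1/m,\qquad\II(X_{B_0};\Sigma_{B_1}(X))\ll1/m.
\end{equation}

Each quantity in (\ref{blocks}) is the mean of the logarithm of a ratio of a joint probability to a product of marginals. The negative part of this logarithm has mean at most $1/\log p$. By Markov's inequality, both logarithms are at most $O(1/m)$ on a set $E_1$ containing half of $E$. Mutual information is at most the relative entropy with respect to any product measure. It follows that (\ref{blocks}) still holds when $X$ is uniform on any thick subset of $E_1$. Disjoint blocks of such an $X$ also have mutual information $O(1/m)$. Thus, for such an $X$ and any $B\subset B_0$,
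\begin{equation}\label{hered}
\iota(\Sigma_B(X),\Sigma_{B_1}(X))+\iota(\Sigma_{B_1}(X),\Sigma(X))\ll1/m.
\end{equation}

Let $\kappa_T$ be $(\log p)^{-1/2}$ plus twice the codensity of $E_1$. Put $\kappa_i=C_1^{T-i}\kappa_T$, where $C_1$ is a large absolute constant. As $C_1^T=m^{O(1)}$, sets of codensity at most $\kappa_0$ are thick. For $0\leq i\leq T$, let $h_i$ be the minimum of $\log_p|\Sigma_B(E')|$ over all $B\subset B_0$ of size $2^ik$ and all $E'\subset E_1$ of codensity at most $\kappa_i$.

Fixing all coordinates but one shows that $h_i\geq\delta/2$. We also have $h_T\leq\alpha$. Indeed, fix an assignment $y$ of the coordinates outside $B_0$. On the set of $x\in E_1$ with $(x_{B_0},y)\in E_1$, the function $\Sigma_{B_0}$ takes at most $p^\alpha$ values. By Cauchy--Schwarz, this set has codensity at most $\kappa_T$ for some $y$.

If $h_0\leq(1+\eta)^{-T}\alpha$, projecting to the relevant block gives (1). Otherwise $h_{i+1}\leq(1+\eta)h_i$ for some $i$. Write $h=h_i$ and $\kappa=\kappa_{i+1}$, and note that $\kappa=o(\eta h)$. Choose $E'$ and $B$ attaining $h_{i+1}$, and split $B$ into halves $B'$ and $B''$.

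Let $\nu$ be the distribution of a sum of $2^ik$ independent uniform elements of $\Gamma$. Its nonzero values lie in at most $p^\kappa$ dyadic ranges. So there are sets $A_1,A_2$, on each of which $\nu$ varies by a factor of at most $2$, such that
\[
E''=\{x\in E':\Sigma_{B'}(x)\in A_1,\ \Sigma_{B''}(x)\in A_2\}
\]
has codensity at most $3\kappa$. The definition of $h$ gives $|A_1|,|A_2|\geq p^h$. Let $\mathcal G$ be the set of pairs $(a_1,a_2)$ such that $E''$ has probability at least $p^{-4\kappa}$ in $\Gamma^n$, conditionally on $\Sigma_{B'}=a_1$ and $\Sigma_{B''}=a_2$. Then $|\mathcal G|\geq p^{-O(\kappa)}|A_1||A_2|$, and $a_1+a_2$ takes at most $p^{(1+\eta)h}$ values on $\mathcal G$. In particular, $|A_1|\leq p^{h+O(\eta h)}$.

Discard the elements of $A_1$ that occur in no pair of $\mathcal G$, and apply Theorem~\ref{BSG}. We obtain $A\subset A_1$ with $\nu(A)\geq p^{-O(\kappa)}$ and $|A\pm A|\leq p^{h+O(\eta h)}$. Moreover,
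\[
E^*=\{x\in E'':\Sigma_{B'}(x)\in A\}
\]
has codensity $O(\kappa)$.

By Cauchy--Schwarz, at least $|E^*|^2/(nN^{n-1})$ ordered pairs of elements of $E^*$ lie on a common line. So $E^*\cap s^{-1}E^*$ has codensity $O(\kappa)$ for all $s$ in a thick set $S\subset\Gamma$. If $C_1$ is large enough, the definition of $h$ now gives $|A\cap s^{-1}A|\geq p^h$ for $s\in S$. Ruzsa's triangle inequality then yields $|A\pm sA|\leq p^{h+O(\eta h)}$.

Finally, let $X$ be uniform on $E^*$, and put $G_0=\Sigma_{B'}(X)$, $G_1=\Sigma_{B_1}(X)$, and $G_2=\Sigma(X)$. Since $\nu\leq2p^{-h}$ on $A$, we have $\HH(G_0)\geq h-O(\kappa)$. Hence $\Delta(\pm sG_0,U_A)\ll\eta h\leq\eta\HH(U_A)$. Together with (\ref{hered}), this gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{A}]
Apply Lemma~\ref{scale} with $k=m^3$, $\alpha=1/12$, and $\eta=T^{-1/2}$. If (2) holds, put $r=3$. If (1) holds, apply the lemma again to $E'$, with $k=1$, $\alpha=e^{-\sqrt T/2}$, and $\eta=1/(4C_0)$. This time (1) is impossible, because $(1+\eta)^{-T}\approx0$ and $N\geq p^\delta$. So (2) holds, and we put $r=\lceil2\log_2T\rceil$. In both cases, with $\lambda=1/(2C_0\eta)$, we have
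\[
\lambda\geq2,\qquad T\lambda^{-r}=o(1),\qquad r\alpha\leq1/4.
\]
Let $\bG_j$ be the family $\pm sG_j$, with a uniform sign and a uniform $s\in S$. Let $\bN$ and $\bN'$ be the sums of $r$ independent copies of $\bG_1$ and of $\bG_2$, respectively. Using the same multipliers in both members, we can apply Lemma~\ref{key} to the pairs $(\bG_0,\bG_1)$ and $(\bN,\bN')$. The error terms are $O(1/m)$ and $O(r/m)$.

Let $\bY_0$ be uniform on $\F_p$, and define $\bY_j=\bY_{j-1}|(\bY_{j-1}+\bN)$, with a fresh copy of $\bN$ at each step. Thus $\bY_T$ is the distribution of a uniform element of $\F_p$ given $T$ noisy observations of it. It is equivariant in the $rT$ multipliers $s$, and $-\bY_T$ is the same family as $\bY_T$.

We first bound its entropy from below. Choose $Z_0$ to maximize $\HH(Z_0)-\lambda\Delta(\bG_0,Z_0)$ over all distributions on $\F_p$. Comparison with $U_A$ gives $\HH(Z_0)\geq\delta/4$. For any independent $V$, comparison with the members of $Z_0|Z_0+V$ and (\ref{two}) give
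\[
\lambda\,\II(Z_0+\bG_0;Z_0+V)\leq\Delta(V,Z_0).
\]
By Lemma~\ref{key}, $\Delta(V+\bG_1,Z_0)\leq\lambda^{-1}\Delta(V,Z_0)+O(1/m)$. Iterating from $V=0$, we get
\[
\Delta(\bN,Z_0)\leq\lambda^{-r}\HH(Z_0)+O(1/m).
\]
A uniform element of $\F_p$ is the sum of $Z_0$ and an independent uniform element. Conditioning on the latter shows that
\[
\HH(\bY_T)\geq\HH(Z_0)-T\Delta(\bN,Z_0)\geq\delta/5.
\]

Now choose $W$ to minimize $\HH(W)+2\Delta(W,\bN')$. Comparison with a constant gives $\HH(W)\leq2r\alpha\leq1/2$. For any independent $Y$, comparison with $W+Y$ gives
\[
\tfrac12\Delta(W,Y)\geq\Delta(W,\bN')-\Delta(W+Y,\bN')=\Delta(W,Y)-\Delta(W+\bN',Y).
\]
By Lemma~\ref{key} and (\ref{two}), the right side is at least $\Delta(W,Y|Y+\bN)-O(r/m)$. Hence
\[
\Delta(W,\bY_j)\leq\tfrac12\Delta(W,\bY_{j-1})+O(r/m),
\]
and so $\Delta(W,\pm\bY_T)\ll r/m\approx0$.

With probability $\gg\delta$, a member $Y$ of $\bY_T$ therefore satisfies $\HH(Y)\geq\delta/10$ and $\Delta(W,\pm Y)\approx0$. By Lemma~\ref{cs}, there is a $Y$ such that $xY$ has these properties for a dense set of $x$. Take $Z$ to be the difference of two independent copies of $Y$, and use (\ref{tri}).
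\end{proof}

\section{A family of polynomials}\label{polys}
This section is independent of the others, and $m\geq2$ is any integer. A Laurent polynomial is \emph{short} if its exponents and coefficients are $m^{O(1)}$ in absolute value. Put
\[
r_l(x)=(1-x)(1-x^2)\cdots(1-x^l).
\]
We would like the quotients $r_l/r_k$ to be short, but they are not. Even with the best choice of exponents, which is the problem of Erd\H{o}s and Szekeres~\cite{ES}, the known upper bound for a product of $m$ such factors is $\exp(O(\log^4m))$~\cite{BK}. For our purposes, however, $r_l$ and $1/r_k$ may be corrected separately.

\begin{proposition}\label{ESprop}
There are $Q_l,R_l\in\Z[x,x^{-1}]$, for $1\leq l\leq m$, with $Q_l(1)=R_l(1)=1$, such that $Q_lR_k\,r_l/r_k$ is short whenever $k\leq l$.
\end{proposition}

The proof uses transference to find integer polynomials lying below a given weight, in the spirit of~\cite{Sm}. We isolate that input first.

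\begin{lemma}\label{cover}
Let $\zeta$ run over the primitive $q$-th roots of unity, and let $\lambda_\zeta=\lambda_{\bar\zeta}$ be positive numbers with product $1$. For every real Laurent polynomial $G$ there is a $B\in\Z[x]$ of degree less than $q$ with $|B(\zeta)-G(\zeta)|\leq q^2\lambda_\zeta$ for all $\zeta$.
\end{lemma}
\begin{proof}
The vectors $(B(\zeta)/\lambda_\zeta)_\zeta$ form a lattice in the space of conjugation-symmetric vectors. The inverse different of $\Z[\zeta]$ lies in $q^{-1}\Z[\zeta]$. Taking norms, we see that every nonzero vector of the dual lattice has a coordinate of size at least $1/q$. By~\cite{Ba}, the covering radius of a lattice times the minimum of its dual is at most the dimension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ESprop}]
A polynomial $\sum_{i<n}c_ix^i$ is divisible by $(1-x^a)^{2m}$ if the sums $\sum_{i\equiv b\ (a)}c_i\lfloor i/a\rfloor^j$ vanish for all $b$ and all $j<2m$. For $a\leq m$ there are at most $2m^3$ such sums, and on $\{0,1\}^n$ each takes at most $n^{2m}$ values. By the pigeonhole principle, for some $n=m^{O(1)}$ with $n\geq m$ there is a polynomial $P$ of degree less than $n$ that has coefficients in $\{0,\pm1\}$, has $P(0)\neq0$, and vanishes to order at least $2m$ at every root of $r_m$.

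The polynomials $P(x^i)$, $1\leq i\leq n$, have the same vanishing property. If $z$ is a common root, then two of $z,\dots,z^n$ coincide, so $z$ is a root of unity of order less than $n$. Their greatest common divisor therefore divides $r_T$, where $T=n^2$.

For a root of unity $\zeta$ of order $q\leq T$, let $I_\zeta$ be the arc of the unit circle on which $|x-\zeta|\leq T^{-10}$. These arcs are disjoint. For a polynomial $F\neq0$, let $F^*(\zeta)$ be its first nonzero Taylor coefficient at $\zeta$. The roots of $r_T$ are $T^{-2}$-separated. So if $F$ divides $r_T$ and vanishes to order $j$ at $\zeta$, then
\begin{equation}\label{local}
\tfrac12|F^*(\zeta)||x-\zeta|^j\leq|F(x)|\leq2|F^*(\zeta)||x-\zeta|^j\qquad(x\in I_\zeta).
\end{equation}
Let $\mu_q(F)$ be the geometric mean of $|F^*(\zeta)|$ over the $\zeta$ of order $q$. It is multiplicative in $F$, and it is at least $1$ for $F\in\Z[x]$. Since $\prod_{0<a<q}(1-\zeta^a)=q$, the product of $1-x^a$ over $q$ consecutive exponents has $\mu_q=qa_0$, where $a_0$ is the exponent divisible by $q$. Consequently,
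\begin{equation}\label{mu}
\mu_q(F)\leq(3T^2)^{j+1}
\end{equation}
whenever $F\in\Z[x]$ divides, in $\Z[x]$, a product over $(j+1)q$ consecutive exponents in $[1,3T]$.

Define $\omega_l$ on the unit circle by $\omega_l(x)=\mu_q(r_l)|x-\zeta|^{\lfloor l/q\rfloor}$ on each $I_\zeta$, and $\omega_l(x)=1$ elsewhere. Then $\omega_0=1$. Applying (\ref{mu}) to $r_l/r_k$, with $j=\lfloor l/q\rfloor-\lfloor k/q\rfloor$, gives
\begin{equation}\label{mono}
\omega_l\leq3T^2\omega_k\qquad(0\leq k\leq l\leq m).
\end{equation}

Let $w$ be either $\omega_l/|r_l|$ or $|r_l|/\omega_l$, extended by continuity to the points $\zeta$. Then $|\log w|\leq m^{O(1)}$. Also $w\geq w(\zeta)/2$ on $I_\zeta$, and for each $q\leq T$ the product of $w(\zeta)$ over the $\zeta$ of order $q$ is $1$. Call a Laurent polynomial \emph{$w$-small} if its exponents are $m^{O(1)}$ and it is bounded by $m^{O(1)}w$ on the unit circle.

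It suffices to find a $w$-small $Q\in\Z[x,x^{-1}]$ with $Q(1)=1$. Indeed, the two choices of $w$ then give $Q_l$ and $R_l$, and (\ref{mono}) gives
\[
|Q_lR_kr_l/r_k|\leq m^{O(1)}\omega_l/\omega_k\leq m^{O(1)}.
\]

There are at most $n$ integer polynomials $P_i$, all $w$-small, whose monic greatest common divisor $F$ divides $r_T$ and vanishes at $1$. For $w=|r_l|/\omega_l$, take $r_l$ alone and use (\ref{mono}) with $k=0$. For $w=\omega_l/|r_l|$, take $P_i=P(x^i)/r_l$. These are $w$-small because, on $I_\zeta$ and with $j=\lfloor l/q\rfloor$, Taylor's theorem gives
\[
|P(x^i)|\leq n(2T|x-\zeta|)^{2j}\leq n\,\omega_l(x).
\]

List the cyclotomic factors of $F$ so that the $j$-th copy of $\Phi_q$ appears in order of increasing $jq$. Let $F_i$ be the product of the first $i$ factors, so that $F_1=x-1$. We construct $w$-small real Laurent polynomials $f_i$ and integer polynomials $A_i$ with
\[
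f_i\equiv A_i\pmod{F_i},\qquad A_i(1)=1.
\]
Let $\kappa(x)=((x+2+x^{-1})/4)^{n'}$, where $n'$ is a sufficiently large fixed power of $m$. Start with $f_1=\kappa$ and $A_1=1$.

Suppose that $f_i-A_i=F_iG$ and that the next factor is the $(j+1)$-st copy of $\Phi_q$. Apply Lemma~\ref{cover} with $\lambda_\zeta=w(\zeta)\mu_q(F_i)/|F_i^*(\zeta)|$. Put $A_{i+1}=A_i+F_iB$ and
\[
f_{i+1}=f_i+F_i\sum_{\zeta\text{ of order }q}(B(\zeta)-G(\zeta))\,\kappa(x/\zeta)\,\frac1q\sum_{a=0}^{q-1}(x/\zeta)^a.
\]
Then $f_{i+1}$ is real, and $f_{i+1}-A_{i+1}$ is divisible by $F_i\Phi_q$. By our ordering, $F_i$ divides $r_{(j+1)q}$, and $(j+1)q\leq T$. So (\ref{local}) and (\ref{mu}) bound the contribution of $\zeta$ on $I_\zeta$ by
\[
2q^2w(\zeta)\mu_q(F_i)T^{-10j}\leq6T^4w(\zeta).
\]
Off $I_\zeta$, the factor $\kappa(x/\zeta)$ makes this contribution smaller than $w$. There are at most $T^2$ contributions over all the steps, so every $f_i$ is $w$-small.

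At the end we have $f-A=\sum_iP_iC_i$, where by B\'ezout's identity the $C_i$ are real Laurent polynomials with exponents $m^{O(1)}$. Let $[C_i]$ be obtained by rounding each coefficient of $C_i$ to a nearest integer. Then
\[
Q=A+\sum_iP_i[C_i]=f+\sum_iP_i([C_i]-C_i)
\]
has integer coefficients, is $w$-small, and satisfies $Q(1)=1$.
\end{proof}

\section{Properties of the absorbed dilates}\label{props}
Let $W$ and $Z$ be as in Proposition~\ref{A}. Write $\|\xi\|=\Delta(W,\xi Z)$, and call a subset of $\F_p$ \emph{absorbed} if $\|\xi\|\approx0$ on it. We will extend the absorbed set by sums, products, and certain quotients.

\begin{lemma}\label{sums}
If $\|\xi_i\|\leq\ve\leq1$ for all $i$, then $\|\pm\xi_1\pm\dots\pm\xi_k\|\leq3k\sqrt\ve$.
\end{lemma}
\begin{proof}
Since $Z$ is symmetric, we may take all signs positive. Let $V_i$ be a sum of $K=\lceil\ve^{-1/2}\rceil$ independent copies of $\xi_iZ$, and put $V=\sum_iV_i$. The variables $V_i+\xi_iZ$ are independent given $Z$. So (\ref{self}) gives
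\[
\Delta\Big(V,\sum_i\xi_iZ\Big)\leq\sum_i\II(Z;V_i+\xi_iZ)\leq k/K.
\]
Also $\Delta(W,V)\leq kK\ve$. Now apply (\ref{tri}).
\end{proof}

\begin{lemma}\label{prods}
After replacing $Z$ by a nonzero dilate, there is a dense $S_0\subset\Gamma$ such that, with $D=S_0/S_0$, the product set $D^4$ is absorbed.
\end{lemma}
\begin{proof}
Suppose that $\Delta(W,xY)\approx0$ for all $x$ in a dense set $S$. Choose $m$ admissible for this bound and for the codensity of $S$. For $\mathbf s\in\Gamma^m$, put $Y_{\mathbf s}=\sum_is_iY_i$, where the $Y_i$ are independent copies of $Y$. By (\ref{self}) for families, the mean of $\Delta(Y_{\mathbf s},xY)$ over $\mathbf s\in S^m$ and $x\in S$ is at most $1/m$. So at least half of the $\mathbf s\in S^m$ satisfy $\Delta(Y_{\mathbf s},xY)\leq4/m$ for at least half of the $x\in S$.

By (\ref{line}), there is an $\mathbf s$ such that $y\mathbf s$ is one of these tuples for a dense set of $y$. Fix one such $y_0$ and put $Y'=Y_{\mathbf s}$. Then $\Delta(W,yY')\approx0$ for a dense set of $y$, and $\Delta(y_0Y',xY)\approx0$ for a dense set of $x$.

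Perform this step seven times, starting from $Y=Z$, and use (\ref{tri}). We obtain dense sets $S_1,\dots,S_8$ such that a dilate of $S_1\cdots S_8$ is absorbed. The set $\Gamma^{-1}$ is a dilate of $\Gamma$. By averaging, any two dense sets have dilates with dense intersection. So there is a dense $S_0$ lying in a dilate of each of $S_1,\dots,S_4$ and of each of $S_5^{-1},\dots,S_8^{-1}$.
\end{proof}

The next lemma is where Proposition~\ref{ESprop} is used.

\begin{lemma}\label{div}
There are a dense $R\subset\Gamma$ and an integer $K$ with $1/K\approx0$ such that $u^i\in D$ for all $u\in R/R$ and $|i|\leq K$, and such that
\[
\{\xi/(1-u):\xi\in D^3,\ u\in R/R,\ u\neq1\}
\]
is absorbed.
\end{lemma}
\begin{proof}
Choose $m$ admissible for the codensity of $S_0$ and for $\max_{\xi\in D^4}\|\xi\|$. Put $M_{kl}=Q_lR_kr_l/r_k$, as in Proposition~\ref{ESprop}. For $k<l$ the integer Laurent polynomials $M_{kl}/(1-x)$ are short, and so are the $(M_{ll}-1)/(1-x)$. Let $K=m^{O(1)}$ be at least $m$ and bound all their exponents.

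Choosing dilates at random, we can cover $\{g^j:0\leq j<KN\}$ by $O(KN|S_0|^{-1}\log p)$ dilates of $S_0$. Colour $x\in\Gamma$ by recording, for each $1\leq i\leq K$, a dilate containing $x^i$. The largest colour class is dense, and its ratios $u$ satisfy $u^i\in D$ for $|i|\leq K$. At most $m^2$ elements of $\F_p^\times$ have order at most $m$. So this class has a dense subset $R$ in which all ratios of distinct elements have order greater than $m$.

Let $u$ be such a ratio, so that $r_m(u)\neq0$, and let $\xi\in D^3$. Put $\psi_k=R_k(u)/r_k(u)$ and
\[
X_l=\sum_{k\leq l}\psi_k\xi Z_k,
\]
where the $Z_k$ are independent copies of $Z$. Since $\HH(X_m)\leq1$, some $l\leq m$ has $\Delta(X_{l-1},\psi_l\xi Z)\leq1/m$. Multiply both arguments by $Q_l(u)r_l(u)/(1-u)$. This gives
\[
\Delta\Big(\sum_{k<l}\frac{M_{kl}(u)}{1-u}\xi Z_k,\ \frac{M_{ll}(u)}{1-u}\xi Z\Big)\leq\frac1m,
\]
which is also true if the multiplier vanishes.

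Each coefficient in the first argument is a signed sum of $m^{O(1)}$ elements $\xi u^i\in D^4$. By Lemma~\ref{sums} and (\ref{tri}), we obtain $\|\xi M_{ll}(u)/(1-u)\|\approx0$. The element $\xi(M_{ll}(u)-1)/(1-u)$ is a signed sum of the same kind. Subtracting it and using Lemma~\ref{sums} again gives $\|\xi/(1-u)\|\approx0$, uniformly in $\xi$ and $u$.
\end{proof}

Lemma~\ref{sums} allows multiplication by integers of polynomial size. With division available, we can reach integers of exponential size. This is the main result of the section.

\begin{proposition}\label{dil}
There are $\xi\neq0$ and an integer $s$ with $1/s\approx0$ such that $\{2^j\xi x:0\leq j\leq s,\ x\in S_0\}$ is absorbed.
\end{proposition}
\begin{proof}
Choose $m$ admissible for $1/K$ and for the negligible quantities in Lemmas~\ref{prods} and~\ref{div}. In this proof, shortness refers to this $m$. As before, $[f]$ is obtained from $f$ by rounding coefficients. Put $J=m^3$, $n=m^{10}$, and $s=\lfloor m/10\rfloor$.

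For $1\leq b\leq J$, let $I_b=\{e^{i\theta}:(b-1)\pi/J\leq|\theta|\leq b\pi/J\}$. Let $f_b$ be the convolution of its indicator function with the probability density proportional to $\cos^{2n}(\theta/2)$. The $f_b$ are real Laurent polynomials with exponents in $[-n,n]$. They are nonnegative on the circle and sum to $1$. Moreover, $f_b\leq8^{-m}$ at angular distance at least $\pi/J$ from $I_b$. With $F_b=\sum_{|c-b|\leq2}f_c$, it follows that on the circle
\begin{equation}\label{orth}
f_bF_b=f_b+O(4^{-m}),\qquad f_bF_c=O(4^{-m})\quad(|b-c|\geq5).
\end{equation}

Let $a\in R/R$. Call $b$ \emph{good} if there are $x_c,x_c'\in R$, indexed by $c\equiv b\pmod5$, with $x_b\neq x_b'$ and
\begin{equation}\label{coll}
\sum_{c\equiv b\ (5)}[2^iF_c](a)\,(x_c-x_c')=0\qquad(0\leq i\leq m).
\end{equation}
Let $c$ run over the bad indices in one residue class. Then the map sending $(x_c)$ to $\big(\sum_c[2^iF_c](a)x_c\big)_{i}\in\F_p^{m+1}$ is injective. As $|R|\geq p^{\delta/2}$, the set $\mathcal B$ of bad indices has size $O(m/\delta)$, which is at most $m^2$.

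We next find a polynomial that is tiny on the bad arcs, as in Fekete's theorem. Let $\mathcal B$ be any set of at most $m^2$ indices, and put $f=\sum_{b\in\mathcal B}f_b$. Then $f\leq J8^{-m}$ at all but $O(n/m)$ of the $3n$-th roots of unity. There are more than $2^{sn}$ polynomials of degree less than $n$ with integer coefficients in $[0,2^s]$. Up to accuracy $2^{-s}$, they have only $2^{O(n)}$ possible lists of values at the exceptional roots. Subtracting two with the same list gives an integer polynomial $P_{\mathcal B}\neq0$, with coefficients at most $2^s$ in size, such that $2^sP_{\mathcal B}f=O(1)$ at every $3n$-th root of unity. The exponents of $P_{\mathcal B}f$ lie in $[-n,2n)$, so the coefficients of $2^sP_{\mathcal B}f$ are $O(1)$.

The polynomials $P_{\mathcal B}$ are nonzero modulo $p$, and together they have at most $2^Jn<|R|$ roots in $\F_p$. Choose $a\in R/R$ that is not one of these roots. Let $\mathcal B$ be its set of bad indices, and put $P=P_{\mathcal B}$.

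Fix $j\leq s$ and a good $b$, and let $e=[2^jPf_b]$. Binary expansion gives $e=\sum_{i\leq m}2^ie_i$, where the $e_i$ have coefficients in $\{0,\pm1\}$. The integer Laurent polynomial $\sum_ie_i[2^iF_c]$ differs from $2^jPf_bF_c$ by a short one. By (\ref{orth}), for $c\equiv b\pmod 5$ it is therefore short if $c\neq b$, and it differs from $e$ by a short polynomial if $c=b$. Multiply (\ref{coll}) by $e_i(a)$ and sum over $i$. We get
\[
e(a)(x_b-x_b')=\sum_{c\equiv b\ (5)}L_c(a)(x_c-x_c'),
\]
where the $L_c$ are short integer Laurent polynomials. Divide by $x_b-x_b'$ and put $u=x_b'/x_b$. This expresses $e(a)$ as a signed sum of $m^{O(1)}$ elements of $D^2/(1-u)$. Lemmas~\ref{div} and~\ref{sums} now show that $m^A\|e(a)x\|\approx0$ for all $x\in D$ and every fixed $A$.

Finally, the integer Laurent polynomial $2^jP-\sum_{b\notin\mathcal B}[2^jPf_b]$ is short, by the choice of $P$. One more application of Lemma~\ref{sums} gives $\|2^jP(a)x\|\approx0$ for all $j\leq s$ and $x\in D$. Take $\xi=P(a)/x_0$ for any $x_0\in S_0$.
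\end{proof}

\section{Approximate groups}\label{groups}
For a family $\bY$, let $e(\bY)$ be the mean of $d(Y,Y)$ over its members $Y$. If $e(\bY)\approx0$, a typical member behaves like an approximate subgroup of $(\F_p,+)$. This quantity should not be confused with $d(\bY,\bY)$, which compares two independently drawn members.

\begin{lemma}\label{sub}
There is a family $\bV$ with $\HH(\bV)\gg\delta$, $e(\bV)\approx0$, and $\Delta(W,x\bV)\approx0$ for all $x\in S_0$.
\end{lemma}
\begin{proof}
We remove correlations by conditioning on random observations, as in~\cite{M}. Replace $Z$ by $\xi Z$, with $\xi$ from Proposition~\ref{dil}. Choose $m$ admissible for $1/s$ and for the bound in that proposition. Let $Z_1,\dots,Z_{m^4}$ be independent copies of $Z$.

For $0\leq t\leq m$, a \emph{form of type $t$} is a sum $X=\sum_i\gamma_iZ_i$ whose coefficients are independent binomial variables with parameters $2^t$ and $1/2$. All entropies below are conditioned on the coefficients. Let $\mathcal P_j$ consist of $j$ forms of each type, with independent coefficients. Let $h(t,j)=\HH(X|\mathcal P_j)$, where $X$ is a further form of type $t$.

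Each $h(t,j)$ lies in $[0,1]$ and is nonincreasing in $j$. So there is a $j<m^2$ with $h(t,j)-h(t,j+1)\leq2/m$ for all $t$. For this $j$, choose $t<m$ with $h(t+1,j)-h(t,j)\leq1/m$. If $X$ and $X'$ are further forms of type $t$, then $X+X'$ has type $t+1$. Hence
\[
\II(X;X'|\mathcal P_j)\leq2/m,\qquad\HH(X+X'|\mathcal P_j)\leq h(t,j)+1/m.
\]
Let $\bV$ be $X$ conditioned on $\mathcal P_j$, on $X+X'$, and on all coefficients. Lemma~\ref{ent}(3) and the triangle inequality give $e(\bV)\leq16/m$. Also $\HH(\bV)\geq h(t,j)-3/m$.

To bound $h(t,j)$ from below, resample the coefficient $\gamma_1$ of $X$. With probability at least $1/2$ it changes, and then the two forms determine $Z_1$. By independence and symmetry, $\II(Z_1;\mathcal P_j)\leq j(m+1)/m^4$. Therefore
\[
2h(t,j)\geq\tfrac12\HH(Z_1|\mathcal P_j)\geq\tfrac12\HH(Z)-1/m\gg\delta.
\]

Each $\gamma_i$ is a sum of at most $m+1$ powers $2^l$ with $l\leq s$. So Lemma~\ref{sums} and (\ref{tri}) give $\Delta(W,xX)\approx0$ for all $x\in S_0$ and all choices of coefficients. Conditioning preserves this bound.
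\end{proof}

For a family $\bY$ with an independent copy $\bY'$, put $\bY^+=\bY+\bY'$ and $\bY^-=\bY|(\bY+\bY')$. These are the two operations used in~\cite{GGMT}. If $\bY$ is equivariant, then so are $\bY^\pm$, with twice as many multipliers. We have
\begin{equation}\label{pm}
\HH(\bY^\pm)=\HH(\bY)\pm d(\bY,-\bY),\qquad d(\bY,-\bY)\geq\tfrac12d(\bY,\bY).
\end{equation}
Lemma~\ref{ent}(1) and the triangle inequality give $e(\bY^\pm)\leq4e(\bY)$. Now apply Lemma~\ref{ent}(1) to two independently drawn members of $\bY$ and two copies of a single member of another family $\bV$. With Lemma~\ref{ent}(2), this gives
\begin{equation}\label{super}
d(\bY^+,\bV)+d(\bY^-,\bV)\leq2d(\bY,\bV)+O(e(\bV)).
\end{equation}

\begin{lemma}\label{grow}
Let $\bV$ be an equivariant family with $e(\bV)\approx0$ and $\delta\ll\HH(\bV)\leq3/4$. Then $\HH(\bV^+)\geq1.005\,\HH(\bV)$.
\end{lemma}
\begin{proof}
Put $\sigma=d(\bV,\bV)$. By (\ref{pm}), it suffices to derive a contradiction from $\sigma\leq\HH(\bV)/100$.

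We first claim that if $\sigma$ exceeds a large constant times $e(\bV)$, then at most $2000$ operations $\pm$ lead from $\bV$ to a family $\bY$ with
\[
d(\bY,\bY)\leq\sigma/2,\qquad|\HH(\bY)-\HH(\bV)|\leq4\sigma.
\]
Consider
\[
\Psi(\bY)=d(\bY,\bV)-\frac{(\HH(\bY)-\HH(\bV))^2}{100\sigma},
\]
which equals $\sigma$ at $\bV$. Suppose that $\Psi(\bY)\leq\sigma$, $d(\bY,\bV)\leq2\sigma$, and $d(\bY,\bY)>\sigma/2$. By (\ref{pm}) and (\ref{super}), one of $\bY^\pm$, say $\bY^*$, has
\[
\Psi(\bY^*)\leq\Psi(\bY)-\sigma/2000.
\]
Put $y=d(\bY^*,\bV)$. Then $y\leq5\sigma$ by (\ref{super}), and so $\Psi(\bY^*)\geq y-y^2/(25\sigma)\geq4y/5$. Thus $\Psi(\bY^*)\geq0$ and $y\leq2\sigma$. The process must therefore stop within $2000$ steps, which proves the claim.

Choose $m$ admissible for $e(\bV)$ and for the codensity in the definition of equivariance. Apply the claim $\log_2m$ times, each time to the family just obtained, stopping early if its hypothesis fails. The number of multipliers and the value of $e$ grow by factors $m^{O(1)}$. We reach an equivariant family $\bY$ with $d(\bY,\bY)\approx0$ and $|\HH(\bY)-\HH(\bV)|\leq8\sigma$.

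Some member of $\bY$ is at negligible distance from a random member, both on average and with probability at least $1/2$. By Lemma~\ref{cs}, there are $Y$ and a dense $S$ such that $\delta\ll\HH(Y)\leq0.82$ and $d(Y,bY)\approx0$ for all $b\in S/S$. By Lemma~\ref{ent}(4), there is a set $A$ with $\delta\ll\log_p|A|\leq0.9$ and $d(U_A,bU_A)\approx0$ for these $b$.

A random variable $X$ has collision probability at least $p^{-\HH(X)}$. So for each such $b$, the equation $a_1-ba_2=a_3-ba_4$ has at least $p^{-\ve}|A|^3$ solutions in $A$, where $\ve\approx0$. This contradicts Theorem~\ref{Bour}(1), applied to a set $B\subset S/S$ of size $\min(|A|,|S|)$.
\end{proof}

\section{Proof of Theorem~\ref{MT}}\label{proof}
Suppose that the theorem fails for $C=1,2,3,\dots$. This gives a sequence $(p,g,N_0,\delta_0,\xi_0)$ with
\[
\Big|\frac1{N_0}\sum_{j<N_0}e_p(\xi_0g^j)\Big|>2p^{-\ve},\qquad\ve=\delta_0^C.
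\]
Put $N=\lceil N_0^{1/2}\rceil$ and $\delta=\delta_0/2$, so that $N\geq p^\delta$. Since $\delta\geq\delta_0^2$, the quantity $\ve$ is negligible. Since $p^\ve>2$, so is $1/\log p$. We are thus in the setting of Section~\ref{prelims}.

Let $x_1,\dots,x_{r_0}$ be independent and uniform on $\Gamma$. Multiplying $\xi_0$ by $x_1\cdots x_{r_0}$ shifts the range of summation by at most $r_0N$. This changes the normalized sum by $O(p^{-\delta})$. Averaging, we find a $\xi\neq0$ with
\[
|\E\,e_p(\xi x_1\cdots x_{r_0})|\geq p^{-\ve}.
\]

Choose $m$ admissible for $\ve$, and put $n=m^6$. Let $\nu$ be the distribution of a sum of $n$ independent uniform elements of $\Gamma$. Let $X_1,\dots,X_{r_0}$ be independent, each the difference of two independent samples from $\nu$. H\"older's inequality, applied in each variable in turn, gives
\[
\E\,e_p(\xi X_1\cdots X_{r_0})\geq p^{-(2n)^{r_0}\ve}.
\]

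Let $B=\{y:\nu(y)>p^{-1/12}\}$, so that $|B|\leq p^{1/12}$. Suppose that $\nu(B)\leq1/2$. Conditionally on its first sample lying outside $B$, each $X_i$ takes any given value with probability at most $2p^{-1/12}$. Its conditional distribution is then a mixture of uniform distributions on sets of size at least $p^{1/13}$. By Theorem~\ref{Bour}(2),
\[
p^{-(2n)^{r_0}\ve}\leq r_0\nu(B)+p^{-\tau}.
\]
So in every case $\nu(B)\gg p^{-(2n)^{r_0}\ve}$. Hence $E=\{x\in\Gamma^n:\Sigma(x)\in B\}$ is thick, and Proposition~\ref{A} applies.

Let $W$ be given by that proposition, and let $S_0$ and $\bV$ be given by Lemmas~\ref{prods} and~\ref{sub}. Put $\bY_0=x\bV$ with $x$ uniform on $S_0$, and put $\bY_{i+1}=\bY_i^+$. For $i=O(\log(1/\delta))$, these families are equivariant and satisfy $e(\bY_i)\approx0$. By (\ref{tri}), they also satisfy
\[
\delta\ll\HH(\bY_i)\leq\HH(W)+2^i\Delta(W,\bY_0)\leq3/4.
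\]
Their entropies therefore cannot increase by a factor of $1.005$ at every one of a sufficiently large multiple of $\log(1/\delta)$ steps. A family $\bY_i$ at which they fail to do so contradicts Lemma~\ref{grow}. This proves Theorem~\ref{MT}.\qed

\end{document}
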